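\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Incremental Concave Generalized Flows in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study concave generalized flows in a network whose arcs arrive one at a time. We give a deterministic algorithm that, after each arrival, either provides node prices proving that a given target value is out of reach, or stops with a flow that reaches it up to an error $\eps$. The total time for $m$ arrivals is $m^{1+o(1)}\log^{O(1)}(U/\eps)$, where $U$ bounds the data. The gain functions are given by value oracles, and the arcs may also have convex costs.

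The result holds for every sum of convex functions of two variables. It covers minimum-cost generalized flows under arc insertions, linear programs with two variables per inequality under insertions of inequalities, and the Eisenberg--Gale and Nash bargaining programs as goods arrive. Its main ingredient is a fully dynamic data structure that finds an improving circulation or approximate node potentials in a network with arbitrary gains.
\end{abstract}

\section{Introduction}
In a {\sl generalized flow} problem, the flow on an arc is multiplied by a gain factor on its way from the tail to the head. In the {\sl concave} version of Truemper \cite{Truemper} and Shigeno \cite{Shigeno}, the amount that arrives is an increasing concave function of the amount sent. V\'egh \cite{Vegh} gave a combinatorial algorithm for arbitrary such functions, taking $\tilde O(m^2)$ operations per bit of accuracy on a network with $n$ nodes and $m$ arcs. He also showed that the model contains the linear Fisher market, perfect price discrimination and Arrow--Debreu Nash bargaining.

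A recurring question, raised also in \cite{Vegh}, is how flows with gains compare with ordinary flows. Linear gains are now known to be no obstacle to strongly polynomial algorithms \cite{Vegh17,DKNOV}. The running times, however, are far apart. Ordinary minimum-cost flows can be found in almost-linear \cite{CKLPPS} and even near-linear time \cite{Wice}. Moreover, Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{CKLMP} solve the {\sl incremental} problem in almost-linear total time: arcs are inserted online, and the algorithm detects the first moment at which the optimum passes a given threshold.

With gains, the best bounds we know of in the literature are for a single, static instance. Improving on \cite{DS}, Jiang, Kapralov, Li and Sidford \cite{JKLS} obtain $\tilde O(m+n^{1.5})$ for linear gains. Jiang, Li, Sidford and Zhang \cite{JLSZ} obtain $\tilde O(m+n\sqrt m)$ for concave gains, given self-concordant barriers for the arcs. Both algorithms are randomized. The incremental problem has been studied in its dual form, as satisfiability of a growing system of inequalities in two variables, because of its use in program analysis \cite{HKS,SS}. We know of no earlier subquadratic bound on its total time when the coefficients are arbitrary.

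We show that the incremental problem with arbitrary concave gains and convex costs can be solved deterministically in almost-linear total time, using only value oracles. On sparse networks, the whole sequence of $m$ instances takes less time than the bounds of \cite{JKLS,JLSZ} for one instance. Both answers come with certificates. In particular, the algorithm holds a dual solution at all times, any coordinate of which can be read in subpolynomial time.

Section~\ref{sec:def} defines the problems and states the main results, and Section~\ref{sec:app} derives the applications. Section~\ref{sec:over} reviews earlier methods and outlines ours. Section~\ref{sec:static} constructs a static decomposition of a network with gains, which Section~\ref{sec:dyn} turns into a dynamic data structure. Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:disc} discusses its limits.

\section{Problem definitions}\label{sec:def}
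Let $(V,E)$ be a directed graph. Each arc $e=ij$ has a capacity interval $[\underline u_e,u_e]$. On this interval it has a continuous, nondecreasing, concave gain function $\Gamma_e$ and a convex cost function $c_e$. Each node has a demand $b_i$ and a penalty $M_i>0$. A {\sl pseudoflow} $f$ takes a value in the capacity interval of every arc. The objective is to minimize
\[
\kappa(f)=\sum_{e\in E}c_e(f_e)+\sum_{i\in V}M_i\max\Big\{0,\ b_i+\sum_{e=ij}f_e-\sum_{e=ji}\Gamma_e(f_e)\Big\}.
\]
For $c\equiv0$ this is the {\sl symmetric formulation} of \cite{Vegh}, to which the usual formulation with a sink is reduced there. In the {\sl incremental problem} we start with an arbitrary instance, and further arcs are inserted online. An inserted arc can be left unused at no loss: it has $\underline u_e=0$, $\Gamma_e(0)\ge0$ and $c_e(0)\le0$.

We shall work with a more general problem, which contains the dual of this one. A {\sl two-variable convex sum} is a function
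\[
F(y)=\sum_e h_e(y_{i(e)},y_{j(e)}),\qquad y\in[-1,1]^V,
\]
where $i(e)\ne j(e)$ and each {\sl term} $h_e$ is continuous and convex on the square $[-1,1]^2$. A term in one variable is given a dummy second variable. We start with an arbitrary such sum. An {\sl update} either adds a nonnegative term, possibly involving new variables, or replaces a term by a pointwise larger one.

\subsection{Complexity model}
Let $m$ be a known bound on the number of initial terms plus the number of updates. For flows, it bounds the total number of nodes and arcs. Let $U\ge1$ bound every $|h_e|$. For flows, $U$ bounds the absolute values of the capacities, demands, penalties, gains and costs, and the Lipschitz constants of the costs. We are given a threshold $\tau$ and an accuracy $0<\eps\le1$, and we put $L=\log(mU/\eps)$. Throughout, $\chi$ stands for a quantity of the form
\[
2^{O(\log^{7/8}m)}=m^{o(1)}.
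\]

A term is accessed only by comparing its value at a rational point with a rational number. Such an oracle call counts as one step. For flows we use value oracles for $\Gamma_e$ and $c_e$, and, as in \cite{Vegh}, an arithmetic operation on their answers counts as one step. All other work is measured on a RAM with words of $O(\log m)$ bits.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, initially and after each update of a two-variable convex sum $F$, does one of the following.
\begin{enumerate}[(i)]
\item It holds a point $y\in[-1,1]^V$ with $F(y)\le\tau+\eps$. Any coordinate of $y$ is returned on request in time $\chi L^{O(1)}$.
\item It stops, and returns affine functions $\ell_e\le h_e$ whose sum exceeds $\tau$ everywhere on $[-1,1]^V$.
\end{enumerate}
Apart from the requests, the total running time is $m\chi L^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:flow}
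There is a deterministic algorithm for incremental concave generalized flows with total running time $m\chi L^{O(1)}$. After each insertion, it either holds node prices, accessible as above, that prove $\kappa(f)>\tau$ for every pseudoflow $f$, or it stops and returns a pseudoflow with $\kappa(f)\le\tau+\eps$.
\end{theorem}

The updates may depend on all earlier answers. If the optimum stays in $[1/U,U]$, we can also maintain it within a factor $1+\delta$ in total time $m\chi\log^{O(1)}(mU/\delta)/\delta$. For this, we restart with the next threshold of a geometric sequence whenever the algorithm stops.

\section{Applications to flows, linear programs and markets}\label{sec:app}
By rescaling the variables, Theorem~\ref{thm:main} applies to any box in place of $[-1,1]^V$.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Consider prices $0\le y_i\le M_i$. The profit of sending $\alpha$ units on $e=ij$ is $p_e(\alpha,y)=y_j\Gamma_e(\alpha)-y_i\alpha-c_e(\alpha)$. This is concave in $\alpha$ and affine in $y$, and
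\begin{equation}\label{eq:price}
\kappa(f)=\max_y\Big(b^Ty-\sum_e p_e(f_e,y)\Big).
\end{equation}
Divide each capacity interval into equal parts of length at most $\eps/(8mU)$. Rounding $\alpha$ up to this grid lowers $p_e$ by at most $\eps/(4m)$. Let $h_e(y_i,y_j)$ be the maximum of $p_e(\alpha,y)$ over the grid. It is convex, it is nonnegative for an inserted arc, and binary search evaluates it with $O(L)$ oracle calls. We apply Theorem~\ref{thm:main} to $F=\sum_eh_e-\sum_ib_iy_i$, with threshold $-\tau-3\eps/4$ and accuracy $\eps/4$.

In case (i), (\ref{eq:price}) gives $\kappa(f)\ge-F(y)-\eps/4>\tau$ for every $f$. In case (ii), the minimax theorem gives for each arc an $\alpha$ with $p_e(\alpha,\cdot)\ge\ell_e$ on the price rectangle. Hence some grid point $f_e$ has $p_e(f_e,\cdot)\ge\ell_e-\eps/(4m)$. Binary search finds one, since the minimum of $p_e(\alpha,\cdot)-\ell_e$ over the four corners is concave in $\alpha$. By (\ref{eq:price}), $\kappa(f)\le\tau+\eps$.
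\end{proof}

\begin{corollary}\label{cor:lp}
Consider linear programs with at most $m$ variables and constraints, and with data bounded by $U$. The following tasks take deterministic total time $m\chi L^{O(1)}$.
\begin{enumerate}[(a)]
\item Inequalities in at most two variables each are imposed online on $y\in[-U,U]^n$. After each insertion, hold a point with $c^Ty\le\tau+\eps$ and total violation at most $\eps$, accessible as above, or stop and assert correctly that no feasible point has $c^Ty\le\tau$.
\item Columns with at most two nonzeros are added online to $\min\{c^Tx: Ax=b,\ 0\le x\le u\}$. After each insertion, assert correctly that no feasible point has cost at most $\tau$, or stop with $0\le x\le u$ such that $c^Tx\le\tau+\eps$ and $\|Ax-b\|_1\le\eps$.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume $|\tau|\le mU^2$. Let $M=(2mU^2+1)/\eps$. For (a), start with the terms $c_iy_i$, and represent an inequality $a^Ty\le\beta$ by the term $M\max\{0,a^Ty-\beta\}$. For (b), repeat the previous proof with $\kappa(x)=c^Tx+M\|Ax-b\|_1$, prices in $[-M,M]$, and $p_e(\alpha,y)=\alpha(a_e^Ty-c_e)$. No grid is needed here. In both parts, a penalized value of at most $\tau+\eps$ forces the violation to be at most $\eps$.
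\end{proof}

Part (b) includes minimum-cost generalized flows.

For markets, we use the network of \cite{Vegh}. It has an arc from each good to each interested buyer, whose gain is the buyer's concave utility for that good. The demand of a buyer is her disagreement utility, and she has an arc with logarithmic gain to the sink. Suppose that every buyer must gain at least $1/U$ over her disagreement utility, so that the logarithms are bounded. The arrival of a good, or of a new buyer--good pair, is then a sequence of arc insertions. Theorem~\ref{thm:flow} detects when a target Nash welfare becomes attainable, up to an error $\eps$ in value and feasibility. This covers the Eisenberg--Gale program, price discrimination and nonsymmetric Arrow--Debreu Nash bargaining.

\section{Background and overview}\label{sec:over}
\subsection{Improving circulations}
The interior point method of Chen et al.\ \cite{CKLPPS} solves minimum-cost flow by $m^{1+o(1)}$ augmentations. Each one uses a cycle whose ratio of cost to length is within a factor $m^{o(1)}$ of the best, where costs and lengths come from a barrier function. As observed by van den Brand, Liu and Sidford \cite{BLS}, this method tolerates arc insertions. It then needs a data structure for the cycles that works for arbitrary sequences of changes. For ordinary graphs, such structures are given in \cite{CKLMP,KMPS}, on top of the dynamic distance oracle of \cite{KMP}. We follow this plan, and our main task is to build the data structure for networks with gains.

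From now on, a {\sl network} is a family $E$ of {\sl arcs}. Each arc has an integer column $a_e\in\R^V$ that is {\sl 2-sparse}, that is, has at most two nonzero entries. These have arbitrary signs and absolute values at most $W$, where $W\ge2$. The nodes $v$ with $a_{ve}\ne0$ are the {\sl ends} of $e$. Let $A$ be the matrix of the columns. A {\sl flow} is any vector $x\in\R^E$, and a {\sl potential} is any vector $y\in\R^V$. Given costs $g\in\R^E$, the {\sl defect} of $x$ under $y$ is
\[
d_y(x)=g^Tx-y^TAx .
\]
We write $\one_v$ and $\one_e$ for unit vectors, and $d_y(e)=d_y(\one_e)$. All arcs have length one, since a length can be absorbed by scaling the column and the cost.

\begin{theorem}\label{thm:ds}
There is a number $Q=2^{O(\log^{7/8}m)}$ and a deterministic data structure with the following properties. It maintains an initially empty network of at most $m$ arcs, with integer costs $|g_e|\le W$, under insertions and deletions. At any time it is in one of two states, and it knows which.
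\begin{enumerate}[(A)]
\item It holds a flow $z$ with $\|z\|_1\le1$, $\|Az\|_1\le Q$ and $g^Tz\ge3$.
\item It holds a potential $y$ with $|d_y(e)|\le Q$ for all arcs, and returns any $y_v$ on request in time $\chi\log^{O(1)}W$.
\end{enumerate}
In state (A), the operation {\sc Push} adds $z$ to an implicit flow $x$, which is zero on a newly inserted arc. The structure keeps an explicit $\bar x$ with $\|x-\bar x\|_\infty\le1$ and reports its changes. Their absolute values sum to at most the number of pushes. Deleting $e$ returns $x_e$ exactly. If the arcs carry second integer costs $|g'_e|\le W$, then {\sc Push} returns $g'^Tz$. Insertions, deletions and pushes take amortized time $\chi\log^{O(1)}W$.
\end{theorem}

\subsection{The new ingredients}
The structures for ordinary graphs use two facts that fail with gains. First, a closed walk no longer carries a circulation: it leaves an imbalance, which may have to be cancelled far away. Second, there is no fixed metric, because the cost of crossing an arc depends on the gains met before it.

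Our approach confines the gains to a static object, which we call a {\sl frame}. It is a hierarchy of flows in which each arc takes part in only $m^{o(1)}$ members. If all circulations in the frame have small cost, then a potential with small defects exists. This potential can be computed locally, and it can be prescribed at chosen nodes, provided that the prescription fits a few members of the frame for each such node. Deleting an arc destroys few members. We hand their surviving parts, together with the inserted arcs, to a smaller network, and use its potential as the prescription. No dynamic spanner or dynamic distance oracle is needed.

The frame is built by removing nodes and arcs alternately, as in \cite{CKLPPS,KMP}. To remove nodes, we choose terminals that hit the nearest neighbours of every node, as in \cite{ASZ}. We then measure the imbalance at a node by the cost of disposing of it. In these units, the gains along a short path are nearly one, so an ordinary metric is available locally. Local potentials are glued by a partition of unity, as in Whitney-type extension theorems \cite{LN}. To remove arcs, we combine the clustering step of Baswana and Sen \cite{BS} with a recursion resembling that of \cite{LSY}. Families of cycles with low congestion appear in \cite{PY}, and the rebuilding schedule of Section~\ref{sec:dyn} is the usual one for vertex sparsifiers \cite{CGHPS}.

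\section{Frames}\label{sec:static}
We may assume that $m$ exceeds a suitable absolute constant. Put
\[
\sigma=\big\lceil 2^{\log^{1/2}m}\big\rceil,\qquad K=\big\lceil2^{\log^{3/4}m}\big\rceil,\qquad k=\sigma K .
\]
All networks and families of columns in this section have size at most $m^3$.

\subsection{Removing arcs}
\begin{lemma}\label{lem:sparse}
Given $M$ rational 2-sparse columns on $N$ rows, we can select a set $S$ of at most $(NK+M/\sigma)\log^{O(1)}m$ of them, and find an {\sl expression} for every other column. This is a representation as a sum of at most $\gamma=2^{O(\log^{1/4}m)}$ terms $\lambda s$, with $s\in S$ and $|\lambda|\le1$. Each $s\in S$ occurs in $K^{O(1)}$ expressions. The time per column is polynomial in $K$ and the bit length of the entries.
\end{lemma}
\begin{proof}
We proceed recursively. Discard empty rows, and split the others into copies with at most $k$ nonzeros each. This adds at most $2M/k$ rows. Expressions remain valid when the copies are merged again. Zero columns get the empty expression.

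Call rows $v,w$ neighbours if some column has support $\{v,w\}$. Let $s(v,w)$ be such a column with the largest absolute entry in row $v$. The {\sl list} of $v$ consists of the $K'=\lceil K\ln(4MK)\rceil$ neighbours for which this entry is largest, or of all neighbours if there are fewer.

For each $w$ on the list of $v$, put $s(v,w)$ into $S$. Among the columns with support $\{v,w\}$, also put into $S$ a basis of their span of maximum volume. By Cramer's rule, it expresses the others with coefficients in $[-1,1]$. Treat the columns with support $\{v\}$ in the same way. So far $S$ has at most $3K'+1$ columns per row. We call the columns that are neither selected nor expressed {\sl far}.

Colour the rows with $K$ colours so that every list of length $K'$ contains all colours. A random colouring fails with probability at most $2MKe^{-K'/K}\le1/2$, and the method of conditional expectations finds a good one. For such a list, let $s_i(v)=s(v,w)$ for some member $w$ of colour $i$.

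Next, distribute the far columns into $K$ groups. Each group may have at most $\lceil4M/K\rceil$ columns in all, and at most $4\sigma$ columns meeting any one row. This can be done greedily, because each of the three limits relevant to a column excludes at most $K/4$ groups.

Let $b$ be a column of group $i$, with support $\{u,v\}$. Neither of $u,v$ is on the list of the other. Hence both lists have length $K'$, and $s_i(u)$ and $s_i(v)$ are at least as large as $b$ in rows $u$ and $v$, respectively. So there are $|\lambda|,|\lambda'|\le1$ such that
\[
\hat b=b-\lambda s_i(u)-\lambda's_i(v)
\]
is 2-sparse and supported on rows of colour $i$. For each group we recurse on the columns $\hat b$, and we put $b$ into $S$ if $\hat b$ is selected. Substituting the displayed formula turns an expression of $\hat b$ with $t$ terms into an expression of $b$ with at most $3t+2$ terms.

Far columns exist only if $M>K$, and then a group has at most $5M/K$ columns. The depth of the recursion is thus $D_0=O(\log^{1/4}m)$. This bounds $\gamma$, and it shows that bit lengths grow by a factor $2^{O(D_0)}$. Different groups use disjoint rows. The instances at any one depth therefore have at most $N+2D_0M/k$ rows in total, which gives the bound on $|S|$.

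Finally, suppose that in the recursive calls every column occurs in at most $t\ge1$ expressions. Then $s_i(v)$ enters at most $4\sigma t$ expressions through the columns of group $i$ that meet $v$. A column plays this role for at most one colour at each of its two rows. It also occurs in at most $k$ expressions of columns with its own support. So the bound $t$ becomes $k+8\sigma t$, and in the end it is at most $k(9\sigma)^{D_0}=K^{O(1)}$.
\end{proof}

\subsection{Removing nodes}
A {\sl ground arc} at $v$ is an arc with column $\one_v$.

\begin{lemma}\label{lem:step}
Let $E$ be a network with $m'\le3m^2$ arcs and a ground arc at every node. In time $m'(K\log W)^{O(1)}$ we can find two families of flows, called {\sl cycles} and {\sl links}, and for each node $v$ a set $J(v)$ of $K^{O(1)}$ arcs and a set $H(v)$ of $O(\log m)$ nodes, such that the following hold.
\begin{enumerate}[(a)]
\item Each of these flows $x$ has $\|x\|_1\le1$ and uses $K^{O(1)}$ arcs. The vector $Ax$ is zero for a cycle and 2-sparse for a link.
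\item There are at most $(m'/\sigma)\log^{O(1)}m$ links. Each arc is used by $O(\log m)$ links and by $K^{O(1)}$ cycles.
\item Suppose we are given costs $g$, potentials $p,y'$ and numbers $\beta,\beta'\ge0$, such that $|g^Tx|\le\beta$ for all cycles and $|d_{y'}(x)|\le\beta'$ for all links. Then there is a potential $y$ with
\[
|d_y(e)|\le2^{O(\log^{1/4}m)}\beta'+K^{O(1)}\beta\qquad\text{for all }e\in E.
\]
It has $y_v=p_v$ whenever $|d_p(e)|\le\beta$ for all $e\in J(v)$ and $y'=p$ on $H(v)$. Each $y_v$ is computable in polynomial time from $O(\log m)$ coordinates of $y'$ and $K^{O(1)}$ other numbers, taken from $g$, $p$ and the stored data.
\end{enumerate}
\end{lemma}

The proof occupies the rest of this subsection.

\paragraph{Labels.} For $R\subseteq V$, consider the vectors $r\ge0$ that vanish on $R$ and satisfy
\begin{equation}\label{eq:label}
|a_{ve}|\,r_v\le1+|a_{we}|\,r_w
\end{equation}
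for every arc $e$ and every end $v$ of $e$. Here $w$ is the other end, and the last term is absent if there is none. These vectors form a compact set, thanks to the ground arcs. The set is closed under coordinatewise maximum, so it has a largest member $r^R$. Enlarging $R$ can only decrease $r^R$. We write $r^w$ for $r^{\{w\}}$.

By maximality, every $v\notin R$ has an arc on which $r^R$ satisfies (\ref{eq:label}) with equality. In particular, $r^R_v>0$. Fix one such {\sl tight arc} for each $v\notin R$. Following tight arcs from $v$ gives its {\sl tight walk}. This walk reaches $R$, or ends with an arc that has one end, or runs into a closed loop.

\begin{claim}\label{cl:walk}
If the tight walk from $v$ reaches $w\in R$, then $r^R_v=r^w_v$. Otherwise $r^R_v=r^\emptyset_v$. Consequently, $r^{R\cup R'}=\min\{r^R,r^{R'}\}$ for all $R,R'\subseteq V$.
\end{claim}
\begin{proof}
Let $r=r^R$, and let $r'\ge r$ be $r^w$ or $r^\emptyset$, respectively. Let $\zeta$ be the maximum of $(r'_u-r_u)/r_u$ over the nodes $u\notin R$ of the walk. Suppose it is attained at $u$, whose tight arc $e$ leads to $u'$. Then
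\[
\zeta|a_{ue}|r_u=|a_{ue}|(r'_u-r_u)\le|a_{u'e}|(r'_{u'}-r_{u'})\le\zeta|a_{u'e}|r_{u'}=\zeta(|a_{ue}|r_u-1),
\]
where the terms with $u'$ are zero if $e$ has one end. Hence $\zeta=0$. The last assertion follows by applying this to $R\cup R'$.
\end{proof}

\begin{claim}\label{cl:term}
Within the time bound, we can compute a set $R$ of $O(m'\log m/k)$ nodes and the vector $r=r^R$ such that each $v\notin R$ is an end of at most $k$ arcs, and has $r^w_v<r_v$ for at most $k$ nodes $w$.
\end{claim}
\begin{proof}
Call a node heavy if it is an end of more than $k$ arcs. For every other node $v$, start with $Z=\{v\}$ and compute $r^{V\setminus Z}$. This is a linear program with $|Z|$ variables and $O(k|Z|)$ constraints. If $|Z|<k$ and the tight walk from $v$ leaves $Z$ at a node that is not heavy, add this node to $Z$ and repeat. Let $Z_v$ be the final set. Let $R$ consist of the heavy nodes and a greedy hitting set for those $Z_v$ that have size $k$.

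We show that $r^R_v\le r^{V\setminus Z_v}_v$ for $v\notin R$. If $|Z_v|<k$, the last walk stays in $Z_v$ or reaches a heavy node, and Claim~\ref{cl:walk} applies. Otherwise some $w\in R$ was added to an earlier set $Z$, and
\[
r^R_v\le r^w_v=r^{V\setminus Z}_v\le r^{V\setminus Z_v}_v.
\]
It follows that $r^w_v\ge r_v$ for all $w\notin Z_v$. Also, Claim~\ref{cl:walk} gives $r_v=r_v^{R\cup(V\setminus Z_v)}$, so one more small linear program finds $r_v$.
\end{proof}

\paragraph{Clusters.} Fix these $R$ and $r$, and let $\omega_e=\max_v|a_{ve}|r_v$. Call $e$ {\sl short} if $\omega_e\ge2$. By (\ref{eq:label}), a short arc has two ends $v,w\notin R$, and in either order
\begin{equation}\label{eq:short}
|a_{ve}|r_v\ge\frac{\omega_e}2,\qquad\frac{|a_{we}|r_w}{|a_{ve}|r_v}\le1+\frac2{\omega_e}.
\end{equation}
Let $\dist$ be the distance in the undirected graph of short arcs, with lengths $1/\omega_e$.

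\begin{claim}\label{cl:near}
Suppose that $v\ne w$ are joined by a path of short arcs of length at most $1/4$. Then $r^w_v<r_v$. Moreover, the path carries a flow $x$ with $\|x\|_1\le1$ and $Ax=\one_v/r_v-t\one_w/r_w$, where $|t|\le2$.
\end{claim}
\begin{proof}
Follow $1+r^w_u/r_u$ along the path, starting from the value $1$ at $u=w$. By (\ref{eq:label}) for $r^w$ and by (\ref{eq:short}), an arc $e$ multiplies it by at most $1+2/\omega_e$. At $v$ it is therefore at most $\exp(1/2)<2$.

For the flow, create the imbalance $1/r_v$ at $v$ on the first arc, and balance the inner nodes in turn. By (\ref{eq:short}), the amount to be balanced at a node $u$ is at most $2/r_u$. Hence $|x_e|\le4/\omega_e$.
\end{proof}

We use sparse neighbourhood covers \cite{AP,ABCP}. In an undirected graph with $n$ nodes and edge lengths, and for any $\rho>0$, one can find deterministically in near-linear time a family of {\sl clusters} with three properties. Every ball of radius $\rho$ lies in a cluster. Every node lies in $O(\log n)$ clusters. Every cluster has a rooted spanning tree of radius $O(\rho\log n)$.

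Apply this to the short arcs, on the whole node set, with $\rho=\Theta(1/\log m)$ chosen so that the radii are at most $1/4$. By Claims~\ref{cl:term} and \ref{cl:near}, each cluster $X$ has at most $k$ nodes. Let $o(X)$ be its root. Let $E[X]$ be the set of short arcs inside it, so that $|E[X]|\le k^2$. A cluster containing a node of $R$ is a singleton.

Let $\psi_X(v)$ be proportional to $\min\{1,\dist(v,V\setminus X)/\rho\}$, normalized so that $\sum_X\psi_X(v)=1$. The normalizing sum is at least one. Hence $\sum_X|\psi_X(v)-\psi_X(w)|=O(\log^2m)\dist(v,w)$. For a short arc $e$ with ends $v,w$, let $\theta_{Xe}=\min\{\psi_X(v),\psi_X(w)\}$. For other arcs let $\theta_{Xe}=0$. With $\theta_e=\sum_X\theta_{Xe}$, every arc satisfies
\begin{equation}\label{eq:pu}
(1-\theta_e)\max\{1,\omega_e\}=O(\log^2m).
\end{equation}

\paragraph{Routes.} The tight arcs form a directed graph on $V\setminus R$ with out-degrees at most one. We can delete $O(m'/k)$ nodes so that all its weak components have at most $k$ nodes. Indeed, first break the loop of each larger component. Then repeatedly delete a deepest node whose subtree has more than $k$ nodes. The deleted nodes and the nodes of $R$ are the {\sl terminals}. We do not change $r$.

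Define a linear map $P:\R^V\to\R^E$ as follows. For a terminal, $P\one_v=0$. For another node $v$, whose tight arc $e$ leads to $w$,
\[
P\one_v=(\one_e-a_{we}P\one_w)/a_{ve},
\]
with the second term absent if $e$ has one end. Around a loop this recursion converges geometrically, since $|a_{we}|r_w<|a_{ve}|r_v$. Tightness gives $\|P\one_v\|_1\le r_v$. The vector $\one_v-AP\one_v$ is supported on at most one node, which is a terminal.

In each component choose a root $o$. This is the node whose tight arc does not lead to another node of the component, or, if there is none, a node of the loop. The tight arcs of the other nodes form a {\sl routing tree}. The flow $P\one_v$ is the sum of a flow on the tree path from $v$ to $o$, balanced at its inner nodes, and a multiple of $P\one_o$. By tightness, the norms of these two parts add up to at most $r_v$.

\paragraph{Cycles and links.} We define three kinds of {\sl basic flows}.
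\begin{itemize}
\item For each arc $e$, take $\one_e/\max\{1,\omega_e\}$.
\item For each cluster $X$ and each $v\in X$ other than the root, take the flow $x^{Xv}$ of Claim~\ref{cl:near} on the tree path from $v$ to $o(X)$.
\item For each cluster $X$, take $x^X=x/\max\{\|x\|_1,r_{o(X)}\}$, where $x$ minimizes $\|x\|_1$ among the flows on $E[X]$ with $Ax=\one_{o(X)}$. If there is no such flow, let $x^X=0$.
\end{itemize}
There are $O(m'\log m)$ basic flows. Each basic flow $x$ has $\|x\|_1\le1$, and $Ax$ is 2-sparse with $\sum_vr_v|(Ax)_v|\le3$. Its {\sl projection} $\hat x=x-PAx$ therefore has $\|\hat x\|_1\le4$, and $A\hat x$ is 2-sparse and supported on terminals.

Apply Lemma~\ref{lem:sparse} to the columns $A\hat x$. It selects a set $S$ of at most $(m'/\sigma)\log^{O(1)}m$ projections. There are two kinds of cycles. For every expression $A\hat x=\sum\lambda A\hat s$, we take $(\hat x-\sum\lambda\hat s)/(4\gamma+4)$. For every cluster $X$, we take an orthogonal basis of the flows on $E[X]$ with $Ax=0$, scaled to $\ell_1$-norm one. A projection uses $K^{O(1)}$ arcs. An arc is used by $K^{O(1)}$ projections, because clusters, components and the degrees of nonterminals are at most $k$. With Lemma~\ref{lem:sparse}, this proves (a) and (b) for the cycles.

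The projections in $S$ may overlap heavily, so we cut them up to obtain the links. Each is a sum of at most five pieces of total norm at most $4$. A piece is a multiple of some $\one_e$, of some $x^X$ or of some $P\one_o$, or it is a flow on a path to the root of a routing tree or cluster tree. In each tree, take the union of the paths that occur, and cut it at their starting nodes and at its branching nodes. This gives arc-disjoint segments, at most twice as many as there are paths. Up to scaling, a segment carries a unique flow that is balanced at its inner nodes.

The links are these segment flows, together with the nonzero flows $\one_e$, $x^X$, $P\one_o$ that occur, all scaled to norm one. There are $O(|S|)$ links, and an arc is used by $O(\log m)$ of them. This completes (a) and (b). Note that each projection in $S$ is a combination of links whose coefficients have absolute sum at most $4$.

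Finally, let $J(v)$ be the union of $E[X]$ and the support of $P\one_{o(X)}$, over all clusters $X\ni v$. Let $H(v)$ be the union of the supports of $\one_{o(X)}-AP\one_{o(X)}$ over the same clusters.

\paragraph{Extending a potential.} We now prove (c). First transport $y'$ along the routes, by setting
\[
\hat y_v=g^TP\one_v+y'^T(\one_v-AP\one_v).
\]
Then $d_{\hat y}(x)=d_{y'}(\hat x)$. This is at most $4\beta'$ in absolute value if $\hat x\in S$. Using the cycles of the first kind, we get
\begin{equation}\label{eq:basic}
|d_{\hat y}(x)|\le\beta_1:=4(\gamma+1)(\beta+\beta')\qquad\text{for every basic flow }x.
\end{equation}

Let $\beta_2=\beta_1+2k^3\beta$. For each cluster $X$, with root $o$, we choose a potential $y^X$ on $X$ such that
\begin{equation}\label{eq:local}
|d_{y^X}(e)|\le\beta_2\quad\text{for }e\in E[X],\qquad|y^X_o-\hat y_o|\le\beta_2r_o.
\end{equation}
Suppose first that $|d_p(e)|\le\beta$ on $E[X]$ and on the support of $P\one_o$, and that $y'=p$ on the support of $\one_o-AP\one_o$. Then we take $y^X=p$. This satisfies (\ref{eq:local}), because $\hat y_o-p_o=d_p(P\one_o)$.

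Otherwise we solve (\ref{eq:local}) by a fixed linear programming algorithm. By Farkas' lemma, it is feasible provided that every flow $x$ on $E[X]$ with $Ax=t\one_o$ satisfies
\[
|d_{\hat y}(x)|\le\beta_2\nu,\qquad\text{where }\nu=\|x\|_1+r_o|t|.
\]
By the choice of $x^X$, we can write $x=t'x^X+x'$ with $|t'|\le\nu$ and $Ax'=0$. Then $\|x'\|_1\le2\nu$. The orthogonal basis of the cluster has at most $k^2$ members, and each coefficient of $x'$ in it is at most $k\|x'\|_1$ in absolute value. Thus $|g^Tx'|\le2k^3\beta\nu$, and (\ref{eq:basic}) gives the required inequality.

Comparing the defects of $x^{Xv}$ under $\hat y$ and under $y^X$, we obtain
\begin{equation}\label{eq:close}
|y^X_v-\hat y_v|\le(\beta_1+\beta_2+2\beta_2)r_v\le4\beta_2r_v\qquad\text{for all }v\in X.
\end{equation}
Now define $y_v=\sum_X\psi_X(v)y^X_v$. The assertions about $y_v=p_v$ and about computing $y_v$ follow from the construction. For an end $v$ of an arc $e$, we have
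\[
y_v=\sum_X\theta_{Xe}\,y^X_v+(1-\theta_e)\hat y_v+\sum_X\big(\psi_X(v)-\theta_{Xe}\big)\big(y^X_v-\hat y_v\big).
\]
The weights in the last sum are nonnegative and add up to $1-\theta_e$. Also, $\theta_{Xe}>0$ implies $e\in E[X]$. So (\ref{eq:basic})--(\ref{eq:close}) give
\[
|d_y(e)|\le\beta_2+(1-\theta_e)\max\{1,\omega_e\}\beta_1+8(1-\theta_e)\omega_e\beta_2 .
\]
By (\ref{eq:pu}), this is $O(\beta_2\log^2m)$. Lemma~\ref{lem:step} is proved.\qed

\subsection{The hierarchy}
A {\sl $C$-frame} for a network is an acyclic directed graph of {\sl elements}, together with a set $I(v)$ of at most $C$ elements for each node $v$. The arcs of the network are elements without children. Every other element $q$ is {\sl derived}. It has a 2-sparse integer column $a_q$ with entries bounded by $W$, and at most $C$ children $q'$, with coefficients satisfying $\sum_{q'}|\lambda_{qq'}|\le1$. An element with zero column is {\sl closed}. We require three properties.
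\begin{enumerate}[(F1)]
\item Every derived element has $\|a_q-\sum_{q'}\lambda_{qq'}a_{q'}\|_1\le3$.
\item Every arc has at most $C$ ancestors, and the height of the graph is $O(\log^{1/2}m)$.
\item Let $\beta\ge1$, and let $p$ be a potential with $\|p\|_\infty\le\beta$. Suppose that the elements have costs with $|g_q-\sum_{q'}\lambda_{qq'}g_{q'}|\le\beta$ for derived $q$, and $|g_q|\le\beta$ for closed $q$. Then there is a potential $y$ with $\|y\|_\infty\le C\beta$ and $|d_y(e)|\le C\beta$ for all arcs. It has $y_v=p_v$ whenever $|g_q-p^Ta_q|\le\beta$ for all $q\in I(v)$. Each $y_v$ is computable from $C$ coordinates of $g$ and $p$, in time polynomial in $C$, $\log W$ and their bit lengths.
\end{enumerate}
In (F3), the coordinates of both $p$ and $y$ are integer multiples of $1/W$.

\begin{theorem}\label{thm:frame}
A network with $m'\le m^2$ arcs has a $C$-frame with $C=2^{O(\log^{3/4}m)}$. It can be computed in time $m'C\log^{O(1)}W$.
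\end{theorem}
\begin{proof}
Let $E_0$ be the network. Given $E_i$, add a ground arc at every end of its arcs, and apply Lemma~\ref{lem:step} on these nodes. Each resulting cycle or link $x$ becomes a derived element. Its children are the arcs of $E_i$ that it uses, with coefficients $x_e$; the added ground arcs are left out. Its column is $Ax$ rounded towards zero. Leaving out the ground arcs causes an error of at most $1$, and rounding causes at most $2$. So (F1) holds.

Let $E_{i+1}$ consist of the elements made from links. Then $|E_{i+1}|\le|E_i|/\sqrt\sigma$, and we reach the empty network after $O(\log^{1/2}m)$ rounds. An arc has at most $(O(\log m))^i$ ancestors in $E_i$, each with $K^{O(1)}$ parents. This gives (F2).

Let $J_i,H_i$ be the sets from round $i$, taken to be empty at nodes absent from $E_i$. Put
\[
I_i(v)=(J_i(v)\cap E_i)\cup\bigcup_{w\in H_i(v)}I_{i+1}(w),\qquad I(v)=I_0(v).
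\]
These sets have size $K^{O(1)}$.

For (F3), we construct potentials $y^i$ backwards, starting with $p$ for the empty network. Suppose that the coordinates of $y^{i+1}$ and its defects on $E_{i+1}$ are bounded by $\beta_{i+1}\ge\beta$. Give the ground arcs cost zero. Then the cycles of round $i$ have absolute cost at most $2\beta$, and the links have absolute defect at most $3\beta_{i+1}+\beta$. Apply Lemma~\ref{lem:step}(c) with $y'=y^{i+1}$. Round the result to multiples of $1/W$, which changes each defect by at most $2$. At nodes absent from $E_i$, put $y^i_v=p_v$.

The defects of the ground arcs bound the coordinates of $y^i$. We may therefore take $\beta_i=2^{O(\log^{1/4}m)}\beta_{i+1}+K^{O(1)}\beta$, and then $\beta_0=K^{O(1)}\beta$. Under $p$, a ground arc has absolute defect at most $\beta$. By induction, $y^i_v=p_v$ whenever the condition in (F3) holds on $I_i(v)$. Computing a coordinate branches into $O(\log m)$ calls per round, which makes $K^{O(1)}$ calls in all.
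\end{proof}

\section{The dynamic data structure}\label{sec:dyn}
We prove Theorem~\ref{thm:ds}. Let $D=\lceil\log^{1/8}m\rceil$ and $B=\lceil m^{1/D}\rceil$, so that $B\,C^{O(D)}=\chi$.

\subsection{Levels}
We keep networks $G_0,\dots,G_{D+1}$, where $G_0$ is the input. For $i\le D$, we keep a frame $\mathcal F_i$ for $G_i$ as it was at its last {\sl rebuild}. When a derived element is created, it gets the cost $\sum_{q'}\lambda_{qq'}g_{q'}$, rounded towards zero to an integer.

An element of $\mathcal F_i$ is {\sl dead} if it is an arc since deleted from $G_i$, or an ancestor of such an arc. Otherwise it is {\sl alive}. The network $G_{i+1}$ consists of the following, with their columns and costs:
\begin{enumerate}[(1)]
\item the arcs inserted into $G_i$ since the rebuild and still present;
\item the living members of $I(v)$, for each end $v$ of an arc inserted since the rebuild;
\item the living children of dead elements of $\mathcal F_i$.
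\end{enumerate}
By (F2), an insertion or deletion in $G_i$ causes at most $(C+1)^2$ of them in $G_{i+1}$.

After the $t$-th change of the input, take the least $i$ such that $B^{D-i}$ divides $t$. Rebuild $\mathcal F_i$ for the current $G_i$, and make all later networks and frames empty. In particular, $G_{D+1}$ is empty between operations. At this rebuild, $G_i$ has at most $(C+1)^{2i}B^{D-i+1}\le m^2$ arcs. By Theorem~\ref{thm:frame}, the amortized time per change is $B\,C^{O(D)}\log^{O(1)}W$.

Each arc of $\mathcal F_{i+1}$ is an input arc or an element of an earlier frame. With this identification, the living elements and the input arcs form one acyclic graph. Its height is $O(D\log^{1/2}m)\le\log m$, and each input arc has at most $Y=(C+1)^{D+1}$ ancestors in it. Each element defines a flow in the input network, by $x^e=\one_e$ and $x^q=\sum_{q'}\lambda_{qq'}x^{q'}$. Induction on the height gives
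\begin{equation}\label{eq:elem}
\|x^q\|_1\le1,\qquad\|Ax^q-a_q\|_1\le3\log m,\qquad|g^Tx^q-g_q|\le\log m .
\end{equation}

\subsection{The two states}
Let $\beta^*=\lceil\log m\rceil+4$. We keep a list of the living closed elements with $|g_q|>\beta^*$.

If the list is nonempty, we are in state (A). Take an element $q$ from it. For the purpose of pushing flow, we round all coefficients towards zero to $O(\log(mW))$ binary digits, enough to change every $x^q$ by at most $1/(2W)$ in $\ell_1$-norm. Let $z$ be the resulting flow of $q$, multiplied by the sign of $g_q$. By (\ref{eq:elem}), $\|z\|_1\le1$, $\|Az\|_1\le3\log m+1$ and $g^Tz\ge3$. The second cost of each element's flow is computed exactly when the element is created.

If the list is empty, we are in state (B), by the next lemma.

\begin{lemma}
Suppose that the list is empty, and let $\beta_i=(4C)^{D+1-i}\beta^*$. Then each $G_i$ has a potential $y^i$ whose coordinates and defects are at most $\beta_i$ in absolute value. A coordinate of $y^0$ can be computed in time $C^{O(D)}\log^{O(1)}W$.
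\end{lemma}
\begin{proof}
Let $y^{D+1}=0$. Given $p=y^{i+1}$, replace the cost of every dead element $q$ of $\mathcal F_i$ by $p^Ta_q$. We check the hypotheses of (F3) with $\beta=4\beta_{i+1}$.

A dead closed element now has cost zero, and a living one has absolute cost at most $\beta^*$. The children of a living element are alive, so its cost differs from their combination by at most $1$. Now let $q$ be dead and derived. Each child $q'$ is dead or belongs to $G_{i+1}$, so $|g_{q'}-p^Ta_{q'}|\le\beta_{i+1}$. By (F1),
\[
\Big|g_q-\sum_{q'}\lambda_{qq'}g_{q'}\Big|\le\beta_{i+1}+3\|p\|_\infty\le\beta .
\]

Let $y^i$ be the potential given by (F3). It has the required defects on the surviving arcs of $\mathcal F_i$. If $v$ is an end of an inserted arc, every member of $I(v)$ is dead or belongs to $G_{i+1}$, and therefore $y^i_v=p_v$. So an inserted arc has the same defect as it has in $G_{i+1}$.

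The replaced costs are evaluated only when they are needed. A coordinate of $y^i$ thus requires $O(C)$ coordinates of $y^{i+1}$.
\end{proof}

We take $Q=\beta_0$, which does not depend on $W$.

\subsection{Pushing flow}
Each element has a {\sl buffer}, and the buffer of an input arc $e$ is $\bar x_e$. {\sc Push} adds $\pm1$ to the buffer of the chosen closed element. To {\sl flush} a derived element, we add its buffer, multiplied by the rounded coefficients, to the buffers of its children, and then set it to zero. At all times, $x$ is the sum of the flows of the elements weighted by their buffers.

We flush a derived element whenever its buffer has absolute value at least $1/Y$. We also flush the derived elements that die or are discarded, parents before children. Hence $|x_e-\bar x_e|\le1$, and $\bar x_e=x_e$ when $e$ is deleted.

A flush hands out no more than it removes, in absolute value. So the changes of $\bar x$ sum to at most the number of pushes. To bound the time, consider the sum over all derived elements of the absolute buffer times the height. A push raises this sum by at most $\log m$, and a flush of the first kind lowers it by at least $1/Y$. The other flushes do not raise it, and are charged to the creation of their elements. All buffers have $O(\log^2(mW))$ binary digits after the point. This completes the proof of Theorem~\ref{thm:ds}.\qed

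\section{The incremental algorithm}\label{sec:alg}
The algorithm keeps an affine function $\ell_e<h_e$ for every term. The linear parts of these functions almost cancel, so their sum gives a lower bound on $F$. We raise this bound by an interior point method.

\subsection{A barrier for a single term}
Fix a term $h$. For an affine function $\ell<h$ on the square, let $s=h-\ell$ be its {\sl slack}. For affine $\delta$, define
\[
\phi(\ell)=\ln\int_{[-1,1]^2}s^{-3},\qquad\phi'_\ell(\delta)=\frac{3\int\delta s^{-4}}{\int s^{-3}},\qquad\|\delta\|_\ell=\max_{[-1,1]^2}\frac{|\delta|}s .
\]
Thus $\phi'_\ell(\delta)$ is the derivative of $\phi$ at $\ell$ in direction $\delta$. Up to an additive constant, $\phi$ is the universal barrier \cite{NN} of the set of affine minorants of $h$. We need only the following facts.

\begin{lemma}\label{lem:barrier}
\begin{enumerate}[(a)]
\item If $\ell+\delta\le h$, then $\phi'_\ell(\delta)+\|\delta\|_\ell\le4$.
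\item If $\|\ell'-\ell\|_\ell\le\rho\le1/10$, then $\ell'<h$, and every affine $\delta$ satisfies $\|\delta\|_\ell\le2\|\delta\|_{\ell'}$ and $|\phi'_{\ell'}(\delta)-\phi'_\ell(\delta)|\le40\rho\|\delta\|_\ell$.
\item Suppose that $\xi\le s\le2^{O(L)}$, where $\xi\ge2^{-O(L)}$. Let $\Theta\le2^{O(L)}$ be an integer such that $\Theta\xi$ exceeds a suitable constant. In time $L^{O(1)}$ we can find a basis $\delta_1,\delta_2,\delta_3$ of the affine functions, with coefficients in $\mathbb Z/\Theta$, such that
\[
\|\delta_j\|_\ell\le1,\qquad\sum_j|t_j|\le c_0\Big\|\sum_jt_j\delta_j\Big\|_\ell\quad\text{for all }t\in\R^3.
\]
Here $c_0\ge1$ is an absolute constant. Each $\phi'_\ell(\delta_j)$ can be approximated within $\zeta$ in time $(L/\zeta)^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\Omega=\{(ty,t):y\in[-1,1]^2,\ 0\le t\le1/s(y)\}$ is a sublevel set of the perspective of $s$. It is therefore a convex body in $\R^3$. View $\delta$ as the linear function $(ty,t)\mapsto t\delta(y)$. Then $\|\delta\|_\ell=\max_\Omega|\delta|$. Integrating over $t$ shows that $\phi'_\ell(\delta)$ is four times the mean of $\delta$ on $\Omega$.

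(a) By Minkowski's centroid inequality, the centroid of a convex body in $\R^3$ is at least a quarter of the width away from each supporting plane. So $\phi'_\ell(\delta)\le3\max_\Omega\delta+\min_\Omega\delta$. Here $\max_\Omega\delta\le1$ and $\min_\Omega\delta\le0$, and hence $\|\delta\|_\ell\le1-\min_\Omega\delta$. Add the two bounds.

(b) The slack changes pointwise by a factor in $[1-\rho,1+\rho]$. So $s^{-4}/\int s^{-3}$ changes by a factor within $1\pm13\rho$.

(c) One oracle call tests membership in $\Omega$. The body contains a known ball of radius $2^{-O(L)}$ and lies in a ball of radius $2^{O(L)}$. The ellipsoid method \cite[Chapter 4]{GLS} therefore finds, in time $L^{O(1)}$, a point $w$ and a centred ellipsoid $\mathcal E$ with $w+\mathcal E\subseteq\Omega\subseteq w+O(1)\mathcal E$. Up to constant factors, $\|\delta\|_\ell$ equals the Euclidean norm $(\delta(w)^2+\max_{\mathcal E}\delta^2)^{1/2}$. Take an orthonormal basis for this norm, scale it down by a constant, and round it. The rounding error has norm $O(1/(\Theta\xi))$.

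For the means, use coordinates in which $\mathcal E$ is the unit ball, and a cubic grid whose spacing is a small multiple of $\zeta$. The cells meeting the boundary of $\Omega$ have total volume $O(\zeta)$, and the $\delta_j$ are $O(1)$-Lipschitz. It suffices to average over the $O(\zeta^{-3})$ grid points in $\Omega$.
\end{proof}

\subsection{Description of the algorithm}
Since $|F|\le mU$, we may assume $|\tau|\le mU$. We use the data structure of Theorem~\ref{thm:ds} for $3m$ arcs, with the variables as nodes. Choose powers of two
\[
\Lambda\ge2c_0(Q+2),\qquad\eta=\frac1{512\Lambda},\qquad\xi\le\frac{\eps\eta}{64m\Lambda},
\]
each within a factor two of its bound. Let $\Theta=2^{O(L)}$ be a sufficiently large power of two. The algorithm has a scaling parameter $\mu$. Its {\sl gap} and its {\sl merit function} are
\[
\Delta=\tau+\frac\eps2-\sum_e\ell_e(0),\qquad\Phi=\frac\Delta\mu+\sum_e\phi_e(\ell_e).
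\]

Each term has a reference function $\bar\ell_e$, a basis $\delta_{e1},\delta_{e2},\delta_{e3}$ computed at $\bar\ell_e$ by Lemma~\ref{lem:barrier}(c), and three arcs $e1,e2,e3$. The column of the arc $ej$ is $\Theta$ times the linear part of $\delta_{ej}$, and is thus 2-sparse. Its cost is an integer with
\begin{equation}\label{eq:cost}
\Big|g_{ej}-\Lambda\Big(\frac{\delta_{ej}(0)}\mu-\phi'_{\bar\ell_e}(\delta_{ej})\Big)\Big|\le1 .
\end{equation}
Its second cost is $\Theta\delta_{ej}(0)$, which lets us maintain $\Delta$ exactly. The current function is defined by the implicit flow $x$ of the data structure:
\[
\ell_e=\bar\ell_e+\eta\sum_jx_{ej}\delta_{ej}.
\]
The subroutine {\sc Refresh}$(e)$ deletes the three arcs, if they are present, and so learns $\ell_e$. It subtracts the constant $\xi$ from $\ell_e$, makes the result the new reference function, and inserts three new arcs. The algorithm is shown in Figure~\ref{fig:alg}.

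\begin{figure}[htb]
\begin{center}
\fbox{\parbox{0.95\textwidth}{
\begin{tabbing}
xx\=xxx\=xxx\=\kill
\>\textbf{Algorithm} {\sc Incremental Convex Sum}\\
\>$\mu\leftarrow$ the least power of two that is at least $U$;\\
\>\textbf{for} each initial term \textbf{do} $\ell_e\leftarrow-2U$; {\sc Refresh}$(e)$;\\
\>\textbf{while} $\Delta>\eps/4$ \textbf{do}\\
\>\>\textbf{if} $\Delta<4m\mu$ \textbf{then}\\
\>\>\>$\mu\leftarrow\mu/2$; refresh all terms;\\
\>\>\textbf{else if} the data structure is in state (A) \textbf{then}\\
\>\>\>{\sc Push};\\
\>\>\textbf{else}\\
\>\>\>hold $y=-(\mu\Theta/\Lambda)\,\pi$, where $\pi$ is the potential of state (B);\\
\>\>\>wait for the next update, which concerns some term $e$;\\
\>\>\>\textbf{if} $e$ is new \textbf{then} $\ell_e\leftarrow0$;\\
\>\>\>{\sc Refresh}$(e)$;\\
\>\>\textbf{while} some arc $ej$ has $|\bar x_{ej}|\ge1$ \textbf{do} {\sc Refresh}$(e)$;\\
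\>delete all arcs and \textbf{return} the functions $\ell_e$.
\end{tabbing}}}
\caption{The algorithm for two-variable convex sums. Variables in no term are set to zero.}\label{fig:alg}
\end{center}
\end{figure}

\subsection{Analysis}
At the start of an iteration, $|x_{ej}|<2$ on every arc. Hence $\|\ell_e-\bar\ell_e\|_{\bar\ell_e}\le7\eta$ holds then and throughout a push. By Lemma~\ref{lem:barrier}(b), we always have $\ell_e<h_e$, and
\begin{equation}\label{eq:stale}
|\phi'_{\ell_e}(\delta_{ej})-\phi'_{\bar\ell_e}(\delta_{ej})|\le280\eta\le1/\Lambda .
\end{equation}
Every reference function has slack at least $\xi$. The parameter $\mu$ is halved only when $\mu>\eps/(16m)$. So there are $O(L)$ halvings, and $\eps/(32m)\le\mu\le2U$.

\begin{lemma}\label{lem:steps}
There are $O(mL\Lambda^2)$ pushes and refreshes. At all times, the linear part of $\sum_e\ell_e$ has $\ell_1$-norm at most $\eps/8$, and all slacks are at most $2^{O(L)}$.
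\end{lemma}
\begin{proof}
Initially $\Phi=O(m)$. By (\ref{eq:cost}), (\ref{eq:stale}) and the properties of $z$, a push lowers $\Phi$ by at least $\eta(3-1-1)/\Lambda=\eta/\Lambda$. A refresh lowers the barrier and raises $\Delta/\mu$ by $\xi/\mu\le\eta/(2\Lambda)$. Each refresh in the inner loop deletes an arc with $|\bar x_{ej}|\ge1$, so there are at most as many of these as there are pushes. There are $O(mL)$ other refreshes.

Halving $\mu$ raises $\Phi$ by less than $4m$. A new term contributes at most $\ln(4/\xi^3)=O(L)$. Replacing a term by a larger one does not raise $\Phi$. After $T$ pushes we therefore have
\begin{equation}\label{eq:upper}
\Phi\le O(mL)-\frac{T\eta}{2\Lambda}.
\end{equation}

Only pushes change the linear part of $\sum_e\ell_e$, each by $\eta Az/\Theta$. By the choice of $\Theta$, its norm is at most $\eps/8$ as long as $T\le m^2L$. While this holds, the slacks at any point of the cube are positive and sum to at most $\Delta+3mU$. If $\Delta>0$, it follows that
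\begin{equation}\label{eq:lower}
\Phi\ge\frac\Delta\mu-3m\ln(\Delta+3mU)\ge\frac\Delta{2\mu}-O(mL),
\end{equation}
where the second inequality uses $\mu\le2U$. We have $\Delta>0$ before every push. So (\ref{eq:upper}) and (\ref{eq:lower}) give $T=O(mL\Lambda^2)$, and $T$ never reaches $m^2L$. They also give $\Delta=O(mLU)$ whenever $\Delta>0$, which bounds the slacks.
\end{proof}

\begin{lemma}\label{lem:point}
Whenever the algorithm holds a point $y$, we have $y\in[-1,1]^V$ and $F(y)\le\tau+\eps$.
\end{lemma}
\begin{proof}
Regard the affine functions as defined on all of $\R^V$. By the definition of $y$, the value $-\pi^Ta_{ej}$ equals $\Lambda(\delta_{ej}(y)-\delta_{ej}(0))/\mu$. Combining $|d_\pi(ej)|\le Q$ with (\ref{eq:cost}) and (\ref{eq:stale}), we get
\[
\Big|\frac{\delta_{ej}(y)}\mu-\phi'_{\ell_e}(\delta_{ej})\Big|\le\frac{Q+2}\Lambda\le\frac1{2c_0}.
\]
By parts (b) and (c) of Lemma~\ref{lem:barrier}, every affine $\delta$ in the two variables of $e$ satisfies $\delta(y)/\mu\le\phi'_{\ell_e}(\delta)+\|\delta\|_{\ell_e}$. By part (a), every affine minorant $\ell$ of $h_e$ on the square has
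\[
\ell(y)\le\ell_e(y)+4\mu .
\]
At a point outside the square, these minorants take arbitrarily large values. So $(y_{i(e)},y_{j(e)})$ lies in the square. There, $h_e$ is the supremum of its affine minorants, and thus $h_e(y)\le\ell_e(y)+4\mu$. Summing over the terms and using $\Delta\ge4m\mu$ gives
\[
F(y)\le\sum_e\ell_e(0)+\frac\eps8+\Delta\le\tau+\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:point} gives (i). If the algorithm stops, then $\sum_e\ell_e(0)\ge\tau+\eps/4$. By Lemma~\ref{lem:steps}, $\sum_e\ell_e\ge\tau+\eps/8$ on the cube, which gives (ii).

The bound on the slacks allows us to take $W=2^{O(L)}$, and all coefficients of the $\ell_e$ are dyadic numbers with $L^{O(1)}$ bits. There are $O(mL\Lambda^2)$ pushes and refreshes. Each takes amortized time $\chi L^{O(1)}$, by Theorem~\ref{thm:ds} and Lemma~\ref{lem:barrier}(c). Since $\Lambda=O(Q)$, the total is $m\chi L^{O(1)}$.
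\end{proof}

\section{Discussion}\label{sec:disc}
Up to subpolynomial factors and the dependence on the accuracy, concave gains leave the incremental flow problem as easy as it is without gains. Two restrictions in Theorem~\ref{thm:main} seem hard to remove. If arcs may be deleted as well as inserted, the problem contains fully dynamic $s$--$t$ reachability. This needs polynomial time per operation under the online matrix--vector conjecture \cite{HKNS}. With three variables per term, already the static problem contains general sparse linear programming, since a long inequality can be split by introducing partial sums.

Our update bound is amortized, and the algorithm is not strongly polynomial. An exact answer for linear gains may require an $\eps$ that is exponentially small in $n$, and our bound is then no longer almost linear. It would be interesting to decide feasibility of a growing system of two-variable inequalities exactly, with an almost-linear number of arithmetic operations. Another question is whether the factor $\chi$ can be made polylogarithmic, as it now is for static ordinary flows \cite{Wice}.

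\begin{thebibliography}{99}\small
\bibitem{ASZ} A.~Andoni, C.~Stein, and P.~Zhong. Parallel approximate undirected shortest paths via low hop emulators. In {\em STOC}, 2020.
\bibitem{ABCP} B.~Awerbuch, B.~Berger, L.~Cowen, and D.~Peleg. Near-linear time construction of sparse neighborhood covers. {\em SIAM J. Comput.}, 28, 1998.
\bibitem{AP} B.~Awerbuch and D.~Peleg. Sparse partitions. In {\em FOCS}, 1990.
\bibitem{BS} S.~Baswana and S.~Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. {\em Random Structures Algorithms}, 30, 2007.
\bibitem{BLS} J.~van~den Brand, Y.~P. Liu, and A.~Sidford. Dynamic maxflow via dynamic interior point methods. In {\em STOC}, 2023.
\bibitem{CGHPS} L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, and T.~Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. In {\em FOCS}, 2020.
\bibitem{CKLMP} L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, and M.~Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. In {\em STOC}, 2024.
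\bibitem{CKLPPS} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. {\em J. ACM}, 72(3), 2025.
\bibitem{DKNOV} D.~Dadush, Z.~K. Koh, B.~Natura, N.~Olver, and L.~A. V\'egh. A strongly polynomial algorithm for linear programs with at most two nonzero entries per row or column. In {\em STOC}, 2024.
\bibitem{DS} S.~I. Daitch and D.~A. Spielman. Faster approximate lossy generalized flow via interior point algorithms. In {\em STOC}, 2008.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. {\em Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{HKNS} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In {\em STOC}, 2015.
\bibitem{HKS} J.~M. Howe, A.~King, and A.~Simon. Incremental closure for systems of two variables per inequality. {\em Theoret. Comput. Sci.}, 768, 2019.
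\bibitem{JKLS} S.~Jiang, M.~Kapralov, L.~Li, and A.~Sidford. Generalized flow in nearly-linear time on moderately dense graphs. arXiv:2510.17740, 2025.
\bibitem{JLSZ} S.~Jiang, L.~Li, A.~Sidford, and C.~Zhang. Two-sparse finite-sum optimization. arXiv:2612.06765, 2026.
\bibitem{KMP} R.~Kyng, S.~Meierhans, and M.~Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. In {\em STOC}, 2024.
\bibitem{KMPS} R.~Kyng, S.~Meierhans, M.~Probst Gutenberg, and A.~Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.
\bibitem{LN} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. {\em Invent. Math.}, 160, 2005.
\bibitem{LSY} Y.~P. Liu, S.~Sachdeva, and Z.~Yu. Short cycles via low-diameter decompositions. In {\em SODA}, 2019.
\bibitem{NN} Y.~Nesterov and A.~Nemirovskii. {\em Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
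\bibitem{PY} M.~Parter and E.~Yogev. Low congestion cycle covers and their applications. In {\em SODA}, 2019.
\bibitem{SS} A.~Schutt and P.~J. Stuckey. Incremental satisfiability and implication for UTVPI constraints. {\em INFORMS J. Comput.}, 22, 2010.
\bibitem{Shigeno} M.~Shigeno. Maximum network flows with concave gains. {\em Math. Program.}, 107, 2006.
\bibitem{Truemper} K.~Truemper. Optimal flows in nonlinear gain networks. {\em Networks}, 8, 1978.
\bibitem{Vegh} L.~A. V\'egh. Concave generalized flows with applications to market equilibria. {\em Math. Oper. Res.}, 39, 2014. arXiv:1109.3893.
\bibitem{Vegh17} L.~A. V\'egh. A strongly polynomial algorithm for generalized flow maximization. {\em Math. Oper. Res.}, 42, 2017.
\bibitem{Wice} A.~Wice. Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496, 2026.
\end{thebibliography}
\end{document}
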